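\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SL}{\mathrm{SL}_2(\mathbb{C})}
\newcommand{\sli}{\mathfrak{sl}_2}
\newcommand{\rh}{\mathrm{Mon}}
\newcommand{\SYS}{\mathrm{Syst}}
\newcommand{\Teich}{\mathrm{Teich}(S)}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Ad}{\operatorname{Ad}}

\title[Reducible systems and the covering property]{The Riemann-Hilbert mapping in genus two: reducible systems and the covering property}
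\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Calsamiglia, Deroin, Heu and Loray showed that the monodromy map of $\sli$-systems on genus two curves is a local diffeomorphism at irreducible systems. We prove that it becomes a local diffeomorphism at every system once the character variety is replaced by its symplectic resolution. We then determine where it is a covering map: over a domain meeting its image, this happens exactly when all simple closed curves remain loxodromic. In particular it is a trivial covering over each component of the quasi-Fuchsian locus.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus two, $\Pi$ its fundamental group, and $X\in\Teich$. A traceless matrix $A\in\sli(\Omega^1(X))$ of holomorphic one-forms defines the system $\diff Y+AY=0$. The inverse of a fundamental matrix is a holomorphic map $F:\widetilde X\to\SL$ satisfying
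\begin{equation}\label{eq:F}
\diff F=FA,\qquad F(gx)=\rho_A(g)F(x)\quad(g\in\Pi)
\end{equation}
for a representation $\rho_A$, the {\bf monodromy} of the system. Put
$$\SYS=\{(X,A)\}/\!/\SL,\qquad \Xi=\mathrm{Hom}(\Pi,\SL)/\!/\SL .$$
The Riemann-Hilbert mapping $\rh:\SYS\to\Xi$ sends $(X,A)$ to $[\rho_A]$.

The main theorem of \cite{CDHL} says that its restriction $\SYS^{\irr}\to\Xi^{\irr}$ to the irreducible loci is a local diffeomorphism. This statement leaves out the reducible systems, where $\rh$ has fibres of positive dimension. It also does not say how far a local inverse can be continued. We treat both questions.

The determinant identifies $\SYS$ with the symplectic manifold $T^*\Teich$. The variety $\Xi$ is singular along the reducible characters. Let $\widetilde\Xi\to\Xi$ be the blow-up of this locus, with its reduced structure. By Bellamy and Schedler \cite[Theorem 1.8(ii)]{BS}, who build on \cite{LS}, $\widetilde\Xi$ is smooth and Goldman's form extends to a holomorphic symplectic form on it.

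\begin{theorem}\label{t:local}
The Riemann-Hilbert mapping has a unique holomorphic lift
$$\widetilde{\rh}:\SYS=T^*\Teich\longrightarrow\widetilde\Xi .$$
This lift is a symplectic local biholomorphism at every system, reducible or not.
\end{theorem}

Our global result is the following. Simple closed curves on $S$ are always assumed to be homotopically non trivial, and a matrix is \emph{loxodromic} if its trace is not in $[-2,2]$.

\begin{theorem}\label{t:covering}
Let $U\subset\Xi^{\irr}$ be a connected open set that meets the image of $\rh$. Then
$$\rh:\rh^{-1}(U)\longrightarrow U$$
is a covering map if, and only if, every $\rho\in U$ sends every simple closed curve to a loxodromic element.
\end{theorem}

\begin{corollary}\label{c:QF}
Let $\mathcal Q\subset\Xi$ be a component of the quasi-Fuchsian locus. Then $\rh^{-1}(\mathcal Q)$ has infinitely many components, and $\rh$ maps each of them biholomorphically onto $\mathcal Q$. There is no larger connected open subset of $\Xi^{\irr}$ over which $\rh$ is a covering.
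\end{corollary}

Along quasiconformal deformations no assumption on simple curves is needed, and the estimate is explicit.

\begin{theorem}\label{t:qc}
Let $(X,A)$ be an irreducible system with monodromy $\rho$. Let $f$ be a $K$-quasiconformal homeomorphism of $\bbP^1$ such that $f\rho(g)f^{-1}$ is a M\"obius map for all $g\in\Pi$. Then $f\rho f^{-1}$ is the projectivized monodromy of a system on a curve $X'$ whose Teichm\"uller distance to $X$ is at most $\frac12\log K$.
\end{theorem}

\vskip 0.3cm
{\bf Motivation.}
Systems with monodromy in a discrete group $\Gamma$ correspond to holomorphic curves in $\Gamma\backslash\SL$, and this led Ghys to ask about their monodromies. Theorem \ref{t:qc} shows that genus two curves with irreducible monodromy survive every quasiconformal deformation of $\Gamma$.

After \cite{CDHL}, Biswas and Dumitrescu \cite{BD} proved that $\rh$ is generically an immersion in every genus, and Markovi\'c and To\v si\'c \cite{MT} found its critical locus in $\SYS^{\irr}$. Biswas, Dumitrescu, L.~Heller and S.~Heller \cite{BDHH} constructed systems with Fuchsian monodromy. Lin and Markovi\'c \cite[Theorem 1.1]{LM} then proved that the fibre of $\rh$ over any discrete faithful representation projects to a dense subset of the moduli space of curves. They lift paths in a region of large systems whose determinant has simple zeros. Theorem \ref{t:covering} requires control of all systems at once, including those that are nearly reducible and those whose curve is nearly singular. The fact that the fibres in Corollary \ref{c:QF} are infinite is theirs.

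The model for our global question is the holonomy map of projective structures, which Hejhal \cite{He} showed to be a local homeomorphism but not a covering. See \cite{ST} for quasiconformal deformations and \cite{Ba} for the failure of path lifting in that setting.

\vskip 0.3cm
{\bf Idea of the proofs.}
Sections \ref{s:systems} and \ref{s:local} prove Theorem \ref{t:local}. The ideal of reducible characters pulls back to a principal ideal, so the lift exists. It preserves the symplectic forms on a dense set, hence everywhere, and so it has no critical point.

To lift a path of representations it is enough to bound the Teichm\"uller speed of the curve. We use the family of branched projective structures that \cite{CDHL} attaches to a system. The key remark, made in Section \ref{s:BPS}, is that in genus two \emph{every} quadratic differential vanishes on the branching divisor of one of them. It therefore suffices to deform each of these structures separately with bounded distortion. This gives Theorem \ref{t:qc} at once. For Theorem \ref{t:covering} we bound the variation of the monodromy by the Schwarz lemma (Section \ref{s:simple}) and carry the bound to $X$ along a pleated surface (Section \ref{s:pleated}). The converse, in Section \ref{s:proof}, comes from iterating the Dehn twist about an elliptic curve.

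\section{$\sli$-systems and the cotangent bundle}\label{s:systems}

Let $Q(X)$ be the space of holomorphic quadratic differentials on $X$. In genus two $Q(X)=\mathrm{Sym}^2\Omega^1(X)$, so every element of $Q(X)$ is a product of two holomorphic one-forms. We recall from \cite[Section 2]{CDHL} and \cite{HL} that
$$q(A)=-\det A=\tfrac12\tr A^2$$
identifies $\SYS$ with the bundle $\pi:T^*\Teich\to\Teich$ whose fibres are the $Q(X)$. The system is reducible exactly when $q(A)$ is a square. This locus has the reduced equation $\Delta=0$, where $\Delta$ is the discriminant of $q$ in a holomorphically varying basis of $\Omega^1(X)$. An irreducible system is conjugate to
\begin{equation}\label{eq:normal}
A=\begin{pmatrix}0&\beta\\ \gamma&0\end{pmatrix},\qquad (\beta,\gamma)\text{ a basis of }\Omega^1(X).
\end{equation}
A system is reducible if and only if its monodromy is, because a line subbundle of degree zero of a trivial bundle is constant. The variety $\Xi$ is irreducible, so $\Xi^{\irr}$ is a connected manifold. We often write $\rho$ for $[\rho]$.

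\begin{lemma}\label{l:proper}
The map $(\pi,\rh):\SYS^{\irr}\to\Teich\times\Xi^{\irr}$ is proper.
\end{lemma}

\begin{proof}
Consider systems $(X_n,A_n)$ with $X_n\to X$ and with monodromies $\rho_n$ converging, after conjugation, to an irreducible $\rho$. Write $X_n=\HH^2/j_n(\Pi)$ with $j_n\to j$, and let $F_n$ be as in \eqref{eq:F}. Choose a closed disc $D\subset\HH^2$ whose interior contains a compact fundamental set for $j$. Let $(s_n,t_n)$ be a basis of $\{F_np:p\in\C^2\}$ that is orthonormal in $L^2(D)$.

These maps are uniformly bounded on compact subsets of the interior of $D$, hence by equivariance on all compact subsets of $\HH^2$. A subsequence converges to an orthonormal pair $s,t:\widetilde X\to\C^2$ of $\rho$-equivariant holomorphic maps. The function $\det(s,t)$ descends to $X$, so it is constant.

Suppose it is zero. Then $t=fs$ for a non constant meromorphic function $f$ on $X$. The form $\omega=\det(s,\diff s)$ is not zero, since $\rho$ preserves no line. Hence
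$$\omega,\qquad \det(s,\diff t)=f\omega,\qquad \det(t,\diff t)=f^2\omega$$
are three independent holomorphic one-forms on $X$, which is impossible.

So the matrices $M_n=(s_n,t_n)$ have an invertible limit. The forms $M_n^{-1}\diff M_n$, which are conjugates of the $A_n$, converge to a system with monodromy $\rho$.
\end{proof}

For a Beltrami differential $\mu$ and $\varphi\in Q(X)$, write
$$\langle\mu,\varphi\rangle=\int_X\mu\varphi\,\diff z\wedge\diff\bar z,\qquad
\|\varphi\|=\int_X|\varphi|\,|\diff z\wedge\diff\bar z|,\qquad
\|\mu\|=\sup_{\|\varphi\|=1}|\langle\mu,\varphi\rangle| .$$
The last expression is the Teichm\"uller metric. It is complete, and by Royden \cite{Ro} it equals the Kobayashi metric. The Liouville form $\theta$ takes the value $\langle\diff\pi(\delta),q\rangle$ on a vector $\delta$ tangent to $\SYS$ at $(X,q)$. The form $\diff\theta$ is symplectic and the fibres of $\pi$ are Lagrangian.

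A smooth path of systems can be seen as a path of matrix-valued one-forms $A_t$ on the fixed surface $S$. If the curve has velocity $\mu$ at $t=0$, then $A_t$ is locally a multiple of $\diff z+t\mu\,\diff\bar z+o(t)$. Hence
\begin{equation}\label{eq:01}
\dot A^{0,1}=\mu A .
\end{equation}
Goldman's symplectic form \cite{Go1} on $\Xi^{\irr}$ is given, on two variations of a flat connection, by $\Omega=\int_S\tr(\dot A_1\wedge\dot A_2)$. The next identity is known, see \cite[Section 8]{LM}.

\begin{lemma}\label{l:symplectic}
On $\SYS^{\irr}$ we have $\rh^*\Omega=\diff\theta$.
\end{lemma}

\begin{proof}
By \eqref{eq:01}, $\frac12\int_S\tr(A\wedge\dot A)=\langle\mu,q(A)\rangle$. The right side is $\theta$. The exterior derivative of the left side is $\int_S\tr(\dot A_1\wedge\dot A_2)$.
\end{proof}

\section{Proof of Theorem \ref{t:local}}\label{s:local}

Let $\mathcal I$ be the ideal of functions on $\Xi$ that vanish at the reducible characters. For $g,h\in\Pi$ it contains
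$$f_{g,h}(\rho)=2-\tr\rho(ghg^{-1}h^{-1})=\det\big(\rho(g)\rho(h)-\rho(h)\rho(g)\big).$$

\begin{proposition}\label{p:ideal}
The ideal sheaf generated by $\rh^*\mathcal I$ on $\SYS$ is $(\Delta)$.
\end{proposition}

\begin{proof}
The pull-back of an element of $\mathcal I$ vanishes on $\{\Delta=0\}$, so it is divisible by $\Delta$. Outside this hypersurface both ideals are trivial. It remains to find, at each of its points, elements $g,h$ for which the holomorphic function $(f_{g,h}\circ\rh)/\Delta$ is not zero. We evaluate this function along an arc of systems $A_\varepsilon$ on a fixed curve. We normalize $F=\mathrm{Id}$ at a base point, and put
$$C_\varepsilon=\rho_\varepsilon(g)\rho_\varepsilon(h)-\rho_\varepsilon(h)\rho_\varepsilon(g).$$

\emph{The point $q=0$.} Take $A_\varepsilon=\varepsilon A$ with $A$ as in \eqref{eq:normal}. Then $\Delta$ is a non-zero constant times $\varepsilon^4$. Since $\rho_\varepsilon(g)=\mathrm{Id}+\varepsilon\int_gA+O(\varepsilon^2)$, we get
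\begin{equation}\label{eq:periods}
\det C_\varepsilon=-\varepsilon^4\left(\int_g\beta\int_h\gamma-\int_h\beta\int_g\gamma\right)^2+O(\varepsilon^5).
\end{equation}
The classes of $\beta$ and $\gamma$ are independent in cohomology, so the coefficient is not zero for suitable $g,h$.

\emph{A point $q=\alpha^2\neq0$.} Complete $\alpha$ to a basis $(\alpha,\beta)$ and put
$$A_\varepsilon=\begin{pmatrix}\alpha&\varepsilon\beta\\ \varepsilon\beta&-\alpha\end{pmatrix},\qquad
A^+=\begin{pmatrix}\alpha&\beta\\0&-\alpha\end{pmatrix},\qquad
A^-=\begin{pmatrix}\alpha&0\\ \beta&-\alpha\end{pmatrix}.$$
Now $\Delta$ is a non-zero constant times $\varepsilon^2$. Let $\rho^\pm$ and $C^\pm$ correspond to $A^\pm$. The matrices $C^\pm$ are strictly triangular; call $b^\pm$ their only possibly non-zero entries. Conjugation by a diagonal matrix turns the off-diagonal entries of $A_\varepsilon$ into $(\beta,\varepsilon^2\beta)$, or into $(\varepsilon^2\beta,\beta)$. These systems are $A^\pm+O(\varepsilon^2)$. Therefore
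$$C_\varepsilon=\begin{pmatrix}O(\varepsilon^2)&\varepsilon b^++O(\varepsilon^3)\\ \varepsilon b^-+O(\varepsilon^3)&O(\varepsilon^2)\end{pmatrix},
\qquad\det C_\varepsilon=-\varepsilon^2b^+b^-+O(\varepsilon^4).$$

Choose $g$ with $\re\int_g\alpha\neq0$, so that $\rho^+(g)$ and $\rho^-(g)$ are not scalar. Suppose that $M=\rho^+(g)$ commutes with $\rho^+(\Pi)$, and let $F$ be the map \eqref{eq:F} for $A^+$. Then $F^{-1}MF$ descends to $X$ and is constant. So $M$ commutes with $F$, and with $A^+$. As $\alpha$ and $\beta$ are independent, this forces $M$ to be scalar, a contradiction. The same holds for $\rho^-$.

The conditions $b^+=0$ and $b^-=0$ on $h$ thus define two proper subgroups of $\Pi$. A group is not the union of two proper subgroups, so $b^+b^-\neq0$ for some $h$.
\end{proof}

By Proposition \ref{p:ideal} and the universal property of the blow-up, $\rh$ has a unique holomorphic lift $\widetilde{\rh}$. Let $\widetilde\Omega$ be the extension of $\Omega$ to $\widetilde\Xi$. By Lemma \ref{l:symplectic}, the forms $\widetilde{\rh}{}^*\widetilde\Omega$ and $\diff\theta$ agree on a dense open set, hence everywhere. Since $\diff\theta$ is non degenerate, the differential of $\widetilde{\rh}$ is injective at every point. Both manifolds have dimension six, and Theorem \ref{t:local} follows. \qed

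\begin{remark}
The map $\rh$ contracts the zero section of $T^*\Teich$ to the trivial character. By \eqref{eq:periods}, the ratios $f_{g,h}/f_{g',h'}$ restrict on this section to the squared ratios of the minors of the period matrix. So the lift tells nearby zero systems apart by their periods.
\end{remark}

\section{Branched projective structures}\label{s:BPS}

Let $(X,A)$ be an irreducible system, with monodromy $\rho$ and $F$ as in \eqref{eq:F}. For $p\in\C^2\setminus\{0\}$ put
$$s_p=Fp,\qquad G_p=[s_p]:\widetilde X\to\bbP^1,\qquad \omega_p=\det(s_p,\diff s_p)=\det(p,Ap).$$
The $G_p$ are the developing maps of the branched projective structures of \cite[Section 6]{CDHL}. The branching divisor of $G_p$ is the divisor of $\omega_p$. In the normal form \eqref{eq:normal} we have $\omega_p=p_1^2\gamma-p_2^2\beta$. Hence
\begin{equation}\label{eq:onto}
\{\omega_p:p\neq0\}=\Omega^1(X)\setminus\{0\}.
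\end{equation}

A tangent vector to $\Xi^{\irr}$ at $\rho$ is the cohomology class of a cocycle $c(g)=\dot\rho(g)\rho(g)^{-1}$. We call \emph{$c$-deformation of $G_p$} a continuous function $y\in W^{1,2}_{\mathrm{loc}}(\widetilde X)$ such that
\begin{equation}\label{eq:def}
y(gx)=y(x)+\det\big(s_p(gx),c(g)s_p(gx)\big)\qquad(g\in\Pi).
\end{equation}
For instance, $y=\det(s_p,\zeta s_p)$ is one whenever $\zeta:\widetilde X\to\sli(\C)$ is locally Lipschitz and
\begin{equation}\label{eq:zeta}
\zeta(gx)=c(g)+\Ad\rho(g)\,\zeta(x)\qquad(g\in\Pi).
\end{equation}

\begin{proposition}\label{p:key}
Let $\delta$ be tangent to $\SYS^{\irr}$ at $(X,A)$, and let $C\geq0$. Suppose that for every $p\neq0$ there are a cocycle $c$ representing $\diff\rh(\delta)$ and a $c$-deformation $y$ of $G_p$ with $|\bar\partial y|\leq C|\omega_p|$ almost everywhere. Then $\|\diff\pi(\delta)\|\leq C$.
\end{proposition}

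\begin{proof}
Take a smooth path $(X_t,A_t,F_t)$ tangent to $\delta$, with Beltrami differential $\mu$. Let $\varphi\in Q(X)$. By \eqref{eq:onto} we can write $\varphi=\omega\,\omega_p$ for some $p\neq0$ and $\omega\in\Omega^1(X)$. Take $c$ and $y$ for this $p$.

As in \cite{MT}, put $Z=\dot FF^{-1}$. Differentiating \eqref{eq:F} shows that $\diff Z=F\dot AF^{-1}$, and that $Z$ satisfies \eqref{eq:zeta} for a cocycle cohomologous to $c$. After adding a constant to $Z$, this cocycle is $c$. Then $y_0=\det(s_p,Zs_p)$ is a $c$-deformation of $G_p$, and \eqref{eq:01} gives
$$\bar\partial y_0=\det(p,\dot A^{0,1}p)=\mu\,\omega_p .$$
By \eqref{eq:def}, $y-y_0$ descends to $X$. Stokes' formula yields
$$|\langle\mu,\varphi\rangle|=\left|\int_X\omega\wedge\bar\partial y_0\right|=\left|\int_X\omega\wedge\bar\partial y\right|\leq C\|\varphi\| .\qedhere$$
\end{proof}

\begin{lemma}\label{l:lift}
Let $(\rho_t)_{t\in[0,1]}$ be a smooth path in $\Xi^{\irr}$. Suppose that along every lift defined on an interval $[0,t_0)$, the curve has bounded Teichm\"uller speed. Then the whole path lifts, starting from any point of $\rh^{-1}(\rho_0)$.
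\end{lemma}

\begin{proof}
As $\rh$ is a local diffeomorphism on $\SYS^{\irr}$, it suffices to extend to $t_0$ a lift defined on $[0,t_0)$. By completeness its curves converge as $t\to t_0$. By Lemma \ref{l:proper} the lift accumulates at a point of $\rh^{-1}(\rho_{t_0})$. The local inverse of $\rh$ at that point gives the extension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:qc}]
The Beltrami coefficient $\nu$ of $f$ is $\rho(\Pi)$-invariant, and $k=\|\nu\|_\infty\leq\frac{K-1}{K+1}$. For $t\in[0,1]$, let $f_t$ be the normalized quasiconformal map with coefficient $t\nu$. Put $\rho_t=f_t\rho f_t^{-1}$, lifted to $\SL$ by continuity. These representations have no fixed point on $\bbP^1$, so they are irreducible. By Ahlfors and Bers \cite{AB}, they depend analytically on $t$, and the vector field $w_t=\dot f_t\circ f_t^{-1}$ is continuous, of class $W^{1,2}$, and satisfies
$$|\bar\partial w_t|\leq\frac{k}{1-t^2k^2}.$$
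Differentiating $f_t\rho(g)=\rho_t(g)f_t$ shows that $w_t-\rho_t(g)_*w_t$ is the M\"obius vector field of $c(g)=\dot\rho_t(g)\rho_t(g)^{-1}$.

Consider any system with monodromy $\rho_t$. Represent the vector $w_t(G_p)$ by $\dot s\in\C^2/\C s_p$, and put $y=\det(s_p,\dot s)$. By the last remark, $y$ is a $c$-deformation of $G_p$. In an affine chart where $s_p=u\cdot(1,G_p)$, we have $y=u^2\,w_t\circ G_p$ and $\omega_p=u^2\,\diff G_p$. Thus $|\bar\partial y|\leq k(1-t^2k^2)^{-1}|\omega_p|$.

By Proposition \ref{p:key} and Lemma \ref{l:lift}, the path $\rho_t$ lifts from $(X,A)$. The curve travels a distance at most $\int_0^1k(1-t^2k^2)^{-1}\diff t\leq\frac12\log K$. Finally, $f_1$ and $f$ differ by a M\"obius map.
\end{proof}

\section{Traces of simple closed curves}\label{s:simple}

The identity $\tr M\tr N=\tr MN+\tr MN^{-1}$ resolves crossings, so the traces $\tr_a$ of simple closed curves $a$ generate the ring $\C[\Xi]$. We fix simple closed curves $d_1,\dots,d_r$ whose traces embed $\Xi$ in $\C^r$. No $\tr_a$ is constant, as one sees by comparing the trivial representation with a Fuchsian one.

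\subsection{Twist flows}
Let $a$ be a simple closed curve, and $B\subset\Xi^{\irr}$ a coordinate ball on which $\tr_a\neq\pm2$. Choose $\lambda_a$ holomorphic on $B$ with $\tr_a=2\cosh\lambda_a$. For $\rho\in B$ write $\rho(a)=\exp(\lambda_aE)$, where $E$ has eigenvalues $\pm1$. Let $\Phi^t(\rho)$ be obtained by cutting the local system along $a$ and regluing it by $\exp(tE)$. Then $(t,\rho)\mapsto\Phi^t(\rho)$ is a holomorphic map $\C\times B\to\Xi$, and
\begin{equation}\label{eq:twist}
\Phi^{t+2\pi i}(\rho)=\Phi^t(\rho),\qquad \Phi^{t+\lambda_a(\rho)}(\rho)=T_a\,\Phi^t(\rho),
\end{equation}
where $T_a$ is the Dehn twist about $a$, in the appropriate direction. By Goldman \cite{Go2}, $\Phi^t$ is, on $B$, the flow of the holomorphic vector field $H_a$ defined by
\begin{equation}\label{eq:ham}
\Omega(H_a,\cdot)=\pm e\,\diff\lambda_a,
\end{equation}
where $e\neq0$ is a universal constant.

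\subsection{Uniform estimates}
Until the end of Section \ref{s:pleated}, $U\subset\Xi^{\irr}$ is an open set on which all simple closed curves are loxodromic, and $\mathcal K\subset U$ is compact. We fix a Hermitian metric $|\cdot|$ on $U$. We choose the local functions $\lambda_a$ with $\re\lambda_a>0$, so that $2\re\lambda_a$ is the translation length of $\rho(a)$ in $\HH^3$.

\begin{lemma}\label{l:systole}
There are $C>0$ and $\varepsilon\in(0,1)$ such that, for all simple closed curves $a$, all $\rho\in\mathcal K$ and all $v\in T_\rho\Xi$,
$$|\diff\lambda_a(v)|\leq C\,\re\lambda_a(\rho)\,|v|\qquad\text{and}\qquad \re\lambda_a(\rho)\geq\varepsilon .$$
\end{lemma}

\begin{proof}
It suffices to work on $B'$, where $B'\Subset B\subset U$ are concentric coordinate balls. The first inequality is the Schwarz--Pick lemma for $\lambda_a:B\to\{\re>0\}$. It implies that any two values of $\re\lambda_a$ on $B'$ have a ratio bounded independently of $a$.

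By Baire's theorem there is $\rho_*\in B'$ at which no $\diff\lambda_a$ vanishes. It remains to bound $\ell=\re\lambda_a(\rho_*)$ from below. By \eqref{eq:ham}, $|H_a|\leq C'\ell$ on $B'$, with $C'$ independent of $a$. So there is $\eta>0$, independent of $a$, such that
$$\Phi^t(\rho_*)\in B'\qquad\text{for }|t|<\eta/\ell .$$

Let $\mathcal E$ be the set of $t\in\C$ such that $\Phi^t(\rho_*)$ has a non loxodromic simple closed curve. Since $H_a(\rho_*)\neq0$, one of the entire functions $t\mapsto\tr_{d_j}\Phi^t(\rho_*)$ is not constant. It takes a value in $[-2,2]$, so $\mathcal E\neq\emptyset$. By \eqref{eq:twist}, $\mathcal E$ is invariant under translation by $2\pi i$ and by $\lambda_a(\rho_*)$. Hence it contains a point with $|t|\leq\ell+\pi$. We conclude that $\ell(\ell+\pi)\geq\eta$.
\end{proof}

We regard a point $o\in\HH^3$ as a Hermitian norm $|\cdot|_o$ of determinant one on $\C^2$, and use the same symbol for the operator norm. Then $|Z|_{o'}\leq \exp(d(o,o'))\,|Z|_o$ for every matrix $Z$. Let $\mathcal A=\{a_1,b_1,a_2,b_2\}$ be a standard system of generators of $\Pi$. The point of the next lemma is that its constant does not depend on $\psi$.

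\begin{lemma}\label{l:cocycle}
For every $R$ there is $C$ with the following property. Let $[\rho]\in\mathcal K$, $\psi\in\mathrm{Aut}(\Pi)$ and $o\in\HH^3$ satisfy $d(o,\rho(\psi g)o)\leq R$ for all $g\in\mathcal A$. Then every $v\in T_\rho\Xi$ is represented by a cocycle $c$ with $|c(\psi g)|_o\leq C|v|$ for all $g\in\mathcal A$.
\end{lemma}

\begin{proof}
After conjugation, $o$ is the standard norm. By the Dehn--Nielsen theorem, $\psi$ permutes the classes of simple closed curves. Hence $\rho'=\rho\circ\psi$ belongs to the set $\mathcal C$ of representations whose generators move $o$ by at most $R$, and for which $[a_1,b_1]$ has translation length at least $2\varepsilon$. This set is compact. It consists of irreducible representations, because in a reducible one all commutators have trace $2$.

On the manifold of irreducible representations, the map $\tau=(\tr_{d_1},\dots,\tr_{d_r})$ has constant rank, and $\ker\diff\tau$ is the space of coboundaries. By compactness of $\mathcal C$, the class $\psi^*v$ has a representative whose values on $\mathcal A$ are bounded by a constant times
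$$|\diff\tau(\psi^*v)|=\max_j|\diff\tr_{\psi d_j}(v)|=\max_j|2\sinh(\lambda_{\psi d_j})\,\diff\lambda_{\psi d_j}(v)| .$$
The numbers $2\cosh\lambda_{\psi d_j}(\rho)=\tr\rho'(d_j)$ are bounded in terms of $R$. By Lemma \ref{l:systole}, the right side is at most a constant times $|v|$.
\end{proof}

\section{Pleated surfaces and the speed of the curve}\label{s:pleated}

The visual metric from $o\in\HH^3$ pulls back, under a map $G=[s]$ to $\bbP^1$, to
\begin{equation}\label{eq:visual}
|\diff G|_o=\frac{2\,|\det(s,\diff s)|}{|s|_o^2}.
\end{equation}
We need the following part of Thurston's description of projective structures; see \cite{KT}, \cite{KP} and \cite[Section 4]{Du}.

\begin{theorem}[Thurston]\label{t:thurston}
Let $\Sigma$ be a closed surface of genus at least two with an unbranched projective structure, of developing map $G$. Let $m$ be its Thurston metric, the pointwise infimum of the Poincar\'e metrics of the round discs in $\widetilde\Sigma$. There are a hyperbolic surface $Y$, a $1$-Lipschitz map $\kappa:(\Sigma,m)\to Y$ homotopic to a homeomorphism, and a $1$-Lipschitz map $P:\widetilde Y\to\HH^3$ equivariant under the holonomy, such that
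$$m=|\diff G|_{P(\kappa(x))}\qquad\text{at every }x\in\widetilde\Sigma .$$
The pair $(Y,\kappa)$ is natural under projective and anti-projective isomorphisms.
\end{theorem}

\begin{proposition}\label{p:speed}
There is a constant $C$, depending only on $\mathcal K$, $U$ and the metric on $U$, such that
$$\|\diff\pi(\delta)\|\leq C\,|\diff\rh(\delta)|$$
for every vector $\delta$ tangent to $\SYS$ at a point of $\rh^{-1}(\mathcal K)$.
\end{proposition}

\begin{proof}
Let $(X,A)$ be this point, $\rho$ its monodromy and $v=\diff\rh(\delta)$. Fix $p\neq0$. We construct the deformation of $G_p$ required by Proposition \ref{p:key}. No constant below depends on $X$, $A$, $p$ or $v$.

\smallskip
\emph{Step 1: doubling.} The map $G_p$ has one or two branch points on $X$. Around them choose disjoint coordinate discs $\{|z|<2\}$ in which $G_p=z^n$ up to a M\"obius map, with $n\in\{2,3\}$. Let $X_0$ be the complement of the discs $\{|z|<1\}$. Its boundary develops into round circles. By reflection, the double $\Sigma$ of $X_0$ carries an unbranched projective structure with an anti-projective involution fixing $\partial X_0$. We apply Theorem \ref{t:thurston} to $\Sigma$.

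A component of $\partial X_0$ has a neighbourhood $\{\frac12<|z|<2\}$ in $\Sigma$ with developing map $w=z^n$. At a point of $\{|z|=1\}$, the disc of radius $\frac12$ centred at $w$ lifts to this annulus. So $m\leq4|\diff w|$ there, and the component has $m$-length at most $24\pi$. By naturality, $\kappa$ maps it into the fixed set of an orientation reversing isometric involution of $Y$, hence into a simple closed geodesic.

Let $Y'\to Y$ be the covering corresponding to $\pi_1(X_0)$, and $N$ its convex core. The map $\kappa$ lifts to $\kappa':X_0\to Y'$, which is homotopic to a homeomorphism onto $N$. We use this homeomorphism to regard $N$ topologically as a subsurface of $X$. By the previous paragraph,
\begin{equation}\label{eq:boundary}
\kappa'(\partial X_0)\subset\partial N,
\end{equation}
and the components of $\partial N$ have length at most $24\pi$.

Let $\widehat Y\to Y'$ be the Galois covering defined by $\pi_1(X_0)\to\Pi$, and let $\widehat X_0\subset\widetilde X$ be the preimage of $X_0$. The holonomy on $\pi_1(X_0)$ factors through $\rho$. So $\kappa'$ and $P$ induce $\Pi$-equivariant $1$-Lipschitz maps
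$$(\widehat X_0,m)\xrightarrow{\ \widehat\kappa\ }\widehat Y\xrightarrow{\ P\ }\HH^3 .$$

\smallskip
\emph{Step 2: a marking of bounded size.} Since $P$ is $1$-Lipschitz, Lemma \ref{l:systole} shows that a simple closed geodesic of $N$ of length less than $\varepsilon$ bounds a disc in $X$. If such a geodesic lies in the interior of $N$, then $N$ has two boundary components and the disc contains both. In that case we cut $N$ along the geodesic and call $N_1$ the piece of genus two. Otherwise we put $N_1=N$.

In both cases $N_1$ has genus two and $k\in\{1,2\}$ boundary geodesics, of length at most $24\pi$. Its interior simple closed geodesics have length at least $\varepsilon$. We now use Mumford's compactness argument (see \cite[Chapters 3--6]{Bu}). By Bers' theorem $N_1$ has a pants decomposition of bounded length. So, for a suitable marking, its Fenchel--Nielsen coordinates lie in a fixed compact set, boundary lengths being allowed to vanish. Let $N'$ be obtained from $N_1$ by removing, along each boundary geodesic of length $l$, the collar of width $\operatorname{arcsinh}\big(1/(2\sinh\frac l2)\big)$. This compact surface varies continuously with the coordinates, including at $l=0$. Hence there is an $L$-bi-Lipschitz homeomorphism
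$$j:S_k\longrightarrow N',\qquad L=L(\varepsilon).$$
Here $S_k$ is the complement of $k$ fixed discs with disjoint closures in $S$, with a fixed Riemannian metric.

The complement of $N'$ in $X$ consists of $k$ discs. So $j$ extends to a homeomorphism $S\to X$, which induces an automorphism $\psi$ of $\Pi$. Let $\widehat S_k\subset\widetilde S$ and $\widehat N'\subset\widehat Y$ be the preimages of $S_k$ and $N'$. Then $j$ lifts to a $\psi$-equivariant homeomorphism $\widehat\jmath:\widehat S_k\to\widehat N'$.

Fix a compact set $D\subset\widehat S_k$ whose translates cover $\widehat S_k$, and a point $x_0\in D$. Put $o=P\widehat\jmath(x_0)$. The map $P\widehat\jmath$ is $L$-Lipschitz for the path metric. So for some $R=R(\varepsilon)$, the set $P\widehat\jmath(D)$ and the points $\rho(\psi g)o$, $g\in\mathcal A$, are within distance $R$ of $o$. Let $c$ be the cocycle representing $v$ given by Lemma \ref{l:cocycle}.

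\smallskip
\emph{Step 3: the deformation.} Fix a smooth compactly supported function $\chi$ on $\widetilde S$ that satisfies $\sum_g\chi(g^{-1}x)=1$ and is constant near each lift of the $k$ closed discs. To obtain it, compose any such partition function with the lift of a smooth map $S\to S$ that is homotopic to the identity and constant near each disc. Put
$$\zeta_0(x)=\sum_{g\in\Pi}\chi(g^{-1}x)\,c(\psi g).$$
The cocycle relation gives $\zeta_0(gx)=c(\psi g)+\Ad\rho(\psi g)\,\zeta_0(x)$. Near $D$ only a fixed finite set of terms occurs, and for these terms the same relation gives $|c(\psi g)|_o\leq C_1|v|$. Therefore
$$|\diff\zeta_0(x)|_{P\widehat\jmath(x)}\leq C_2|v|$$
for $x\in D$, and by equivariance for all $x\in\widehat S_k$.

Each component of $Y'\setminus N'$ is attached along one circle, and its fundamental group maps trivially to $\Pi$. So each component of $\widehat Y\setminus\widehat N'$ is attached along one circle, near which $\zeta_0\circ\widehat\jmath^{\,-1}$ is constant. Extend $\zeta_0\circ\widehat\jmath^{\,-1}$ by these constants to a map $\zeta_1$ on $\widehat Y$. By \eqref{eq:boundary}, $\zeta=\zeta_1\circ\widehat\kappa$ is constant near each boundary circle of $\widehat X_0$. Extend it by constants to $\widetilde X$.

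The map $\zeta$ is locally Lipschitz and satisfies \eqref{eq:zeta}. With $u=P\circ\widehat\kappa$, we have $|\diff\zeta|_u\leq LC_2|v|\,m$ almost everywhere on $\widehat X_0$. By Theorem \ref{t:thurston} and \eqref{eq:visual}, $m=2|\omega_p|/|s_p|_u^2$. So the $c$-deformation $y=\det(s_p,\zeta s_p)$ satisfies
$$|\bar\partial y|=|\det(s_p,(\bar\partial\zeta)s_p)|\leq|\bar\partial\zeta|_u\,|s_p|_u^2\leq2LC_2\,|v|\,|\omega_p|$$
on $\widehat X_0$. Elsewhere $\bar\partial y=0$. Proposition \ref{p:key} concludes the proof.
\end{proof}

\section{Proof of Theorem \ref{t:covering}}\label{s:proof}

\subsection{The condition is sufficient}
Suppose that all simple closed curves are loxodromic on $U$. By Proposition \ref{p:speed} and Lemma \ref{l:lift}, every smooth path in $U$ lifts from every point above its origin. A local diffeomorphism with this property, from a non-empty manifold to a connected one, is a covering map.

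\subsection{The condition is necessary}
Suppose that $\rh$ is a covering over $U$, and that $\tr_a$ takes a value in $[-2,2]$ on $U$ for some simple closed curve $a$. The function $\tr_a$ is open, so $\tr_a(\rho_0)\in(-2,2)$ for some $\rho_0\in U$. Take coordinate balls $B'\Subset B\subset U$ centred at $\rho_0$ on which $\tr_a\neq\pm2$, and write $\lambda,H,T$ for $\lambda_a,H_a,T_a$. Note that $\re\lambda(\rho_0)=0$.

Every germ of section of $\rh$ at a point of $B$ extends to a holomorphic section $\sigma$ on $B$. Holomorphic maps do not increase the Kobayashi metric. So there is $C$, independent of $\sigma$, with
\begin{equation}\label{eq:royden}
\|\diff(\pi\sigma)(v)\|\leq C|v|\qquad\text{for all }v\in TB'.
\end{equation}
Fix one section $\sigma$; it exists because $U$ meets the image.

Let $\rho\in B'$ be a point where $\lambda(\rho)\in2\pi i\,\mathbb Q$. Let $n$ be one of the infinitely many integers with $n\lambda(\rho)\in2\pi i\,\mathbb Z$. By \eqref{eq:twist}, $T^n\rho'=\Phi^{n(\lambda(\rho')-\lambda(\rho))}(\rho')$ for $\rho'\in B$. Thus $T^n$ fixes $\rho$, and
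$$\diff_\rho T^n(v)=v+n\,\diff\lambda(v)\,H .$$
The mapping class group commutes with $\rh$ and $\pi$, and acts isometrically on $\Teich$. Apply \eqref{eq:royden} to the section extending the germ $T^{-n}\circ\sigma\circ T^n$ at $\rho$:
$$\|\diff(\pi\sigma)(v+n\,\diff\lambda(v)H)\|\leq C|v| .$$
Letting $n\to\infty$ gives $\diff(\pi\sigma)(H)=0$ at $\rho$ if $\diff_\rho\lambda\neq0$. If $\diff_\rho\lambda=0$, then $H(\rho)=0$ and the same is true.

Since $\lambda$ is open, such points $\rho$ are dense in $B'\cap\{\re\lambda=0\}$. This set disconnects $B'$, so it lies in no proper analytic subset. Hence $\sigma_*H$ is tangent to the fibres of $\pi$ on all of $\sigma(B')$. These fibres are Lagrangian. For $w$ tangent to one of them, \eqref{eq:ham} and Lemma \ref{l:symplectic} give
$$\pm e\,\diff(\lambda\circ\rh)(w)=\diff\theta(\sigma_*H,w)=0 .$$
So the entire function $\tr_a\circ\rh$ on the fibre through $\sigma(\rho_0)$ is constant. Its value at the zero system is $2$, which contradicts $\tr_a(\rho_0)\in(-2,2)$. This proves Theorem \ref{t:covering}. \qed

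\subsection{Proof of Corollary \ref{c:QF}}
By simultaneous uniformization, $\mathcal Q$ is homeomorphic to $\Teich\times\Teich$, so it is simply connected. The fibres of $\rh$ over $\mathcal Q$ are infinite by \cite[Theorem 1.1]{LM}. The first assertion now follows from Theorem \ref{t:covering}.

The rest is a standard property of quasi-Fuchsian space. Suppose $\rh$ is a covering over a connected open set $U\supsetneq\mathcal Q$. Then all simple closed curves are loxodromic on $U$, and some sequence $\rho_n\in\mathcal Q$ converges to a point $\rho\in U\setminus\mathcal Q$. Write $\ell$ for translation lengths, and $\ell_0$ for lengths in a fixed hyperbolic metric. The first inequality of Lemma \ref{l:systole} shows that $\ell_{\rho_n}(a)/\ell_{\rho_1}(a)$ is bounded below, uniformly in $n$ and in the simple curve $a$. So is $\ell_{\rho_1}(a)/\ell_0(a)$, because $\rho_1$ is quasi-Fuchsian.

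Let $Y_n$ be either conformal boundary surface of $\rho_n$. Bers' inequality $\ell_{\rho_n}\leq2\ell_{Y_n}$ \cite{Be} gives $\ell_0\leq C\ell_{Y_n}$ on simple curves. By Mumford compactness, $Y_n=\phi_n(Z_n)$ for mapping classes $\phi_n$ and a bounded sequence $Z_n$. For each simple curve $a$, the lengths $\ell_0(\phi_na)\leq C\ell_{Z_n}(a)$ are bounded. So the $\phi_n$ range over a finite set, and $Y_n$ is bounded. Hence $\rho\in\mathcal Q$, a contradiction. \qed

\section{Higher genus and open questions}

Theorem \ref{t:local} is special to genus two. In higher genus $\Xi$ has no symplectic resolution \cite[Corollary 1.5]{BS}, and $\rh$ is critical at every irreducible system on a hyperelliptic curve \cite{MT}. Our proof of the covering property also stops at genus two, since Lemma \ref{l:proper} and Proposition \ref{p:key} both use $\dim\Omega^1(X)=2$.

Two questions remain in genus two. We have not decided whether the open set where all simple closed curves are stably loxodromic has components other than the quasi-Fuchsian ones. This is a problem about representations alone, of the kind studied in \cite{TW}. Nor do we give a combinatorial labelling of the sheets in Corollary \ref{c:QF}. The corollary reduces that problem to describing the systems with one given Fuchsian projective monodromy.

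\end{document}
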